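\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{\textbf{Graph products generated by bireversible automata and simple lattices in products of buildings}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\dual}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\maketitle

\begin{abstract}
We prove that every graph product of finite groups of order at least $3$ is generated by a bireversible automaton. We also construct bireversible automata for which the group and the dual group are graph products over any two prescribed irreducible graphs, and together form a simple group. This gives simple cocompact lattices in products of two right-angled buildings of arbitrary irreducible non-spherical types, in particular in products of two hyperbolic buildings of arbitrarily large dimension.

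\vspace{0.2cm}\textit{2020 Mathematics Subject Classification}: 20F65, 20M35, 20E32, 20E42
\end{abstract}

\section{Introduction}

A finite automaton is a very short description of a group, and the groups that have such descriptions include some of the least expected ones (see \cite{Nek}). A basic problem is to decide which familiar groups occur in this way. A well-known instance is the realization of the lamplighter group $\Z_2\wr\Z$ in \cite{GZ}.

The problem is especially interesting for bireversible automata, which remain automata however often one passes to the inverse or to the dual. They were introduced by Macedo\'{n}ska, Nekrashevych and Sushchansky \cite{MNS} to describe the commensurator of a tree lattice. Glasner and Mozes \cite{GM} showed that such an automaton encodes a lattice in a product of two trees. Lattices of this kind include the non-residually finite groups of Wise \cite{Wise} and the simple groups of Burger and Mozes \cite{BM2}.

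The known groups generated by bireversible automata fall into a few families. There are free groups and free products of groups of order two \cite{VV,SVV,SV}, and there are arithmetic groups \cite{GM}. Bondarenko, D'Angeli and Rodaro \cite{BDR} found a self-dual bireversible automaton generating $\Z_3\wr\Z$, and further lamplighter and affine groups were realized in \cite{SS,Fr1,CV}. In the other direction, Francoeur \cite{Fr2} excluded many groups of geometric origin, among them all hyperbolic groups whose boundary is a circle or a Sierpi\'{n}ski carpet. His list leaves out the Menger curve, the other basic one-dimensional boundary.

In this paper we realize a large class of groups which is not of the above kinds. The graph product of groups $V_i$ over a finite graph with vertex set $I$ is obtained from their free product by making $V_i$ and $V_k$ commute whenever $i$ and $k$ are adjacent.

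\begin{theorem}\label{thm_graph}
Every graph product of finite groups of order at least $3$ is generated by a bireversible automaton.
\end{theorem}

For example, the graph product of five copies of $\Z_3$ over a pentagon is generated by a bireversible automaton with $10$ states. This group is hyperbolic and its boundary is the Menger curve \cite{Bou,DO}. The bound $3$ is sharp: with $\Z_2$ in place of $\Z_3$ the boundary is a circle, and \cite{Fr2} applies.

In Theorem~\ref{thm_graph} we have no control over the dual automaton. Our main result prescribes both sides at once. Call a graph \emph{irreducible} if it has at least two vertices and its complement is connected. A graph product $P$ of finite groups is the set of chambers of a locally finite right-angled building $\Delta(P)$.

\begin{theorem}\label{thm_main}
Let $I$ and $J$ be irreducible graphs and let $n$ be a sufficiently large even number. Let $P$ and $Q$ be the graph products of copies of $\Z_2^n$ over $I$ and $J$.
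\begin{enumerate}
\item There is a finitely presented simple group $\Gamma=PQ$ with $P\cap Q=1$ which acts on $\Delta(P)\times\Delta(Q)$ simply transitively on the chambers.
\item The rule by which the generators of $Q$ pass through those of $P$ in $\Gamma$ is a bireversible automaton. It generates $P$ and its dual generates $Q$. If $I=J$, it can be chosen self-dual.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_main}
\begin{enumerate}
\item For $p,p'\geq5$ and large even $n$, a simple group acts properly and cocompactly on the product of the Bourdon buildings $I_{p,2^n}$ and $I_{p',2^n}$.
\item For every $d$ there is a hyperbolic group of virtual cohomological dimension at least $d$ which is generated by a self-dual bireversible automaton, and a simple group which is the product of two copies of it.
\item Every right-angled Artin group embeds in a simple group acting properly and cocompactly on a CAT(0) cube complex.
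\end{enumerate}
\end{corollary}

When the graphs have no edges, the buildings are tree-like and we are in the setting of Burger and Mozes \cite{BM2}. The closest result beyond trees known to us is due to Amir and Lazarovich \cite{AL}. They construct simple cocompact lattices in the product of a tree and the two-dimensional Davis complex of an Odd graph. The simple Kac--Moody lattices of Caprace and R\'{e}my \cite{CR} act on products of two buildings of any dimension, but they are not cocompact. We know of no earlier simple cocompact lattice in a product of two buildings neither of which is quasi-isometric to a tree.

The plan of the proof of Theorem~\ref{thm_main} is that of \cite{BM1,BM2}: deduce density of the projections from local conditions, apply a normal subgroup theorem, and insert a subgroup that is not residually finite. A local density criterion for Davis complexes also appears in \cite{AL}. The new ingredients are a presentation in which the compatibility conditions in all dimensions hold automatically, and a density argument that works for every right-angled building. The proof of Theorem~\ref{thm_graph} uses transitivity of the dual automaton, as in \cite{Nek,VV,SV}. Its letters are elements of the commensurator of a graph product, a group studied by Haglund \cite{Hag} and by Kubena and Thomas \cite{KT}.

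\section{Preliminaries}

An automaton $\cA$ with a finite set of states $S$ over a finite alphabet $X$ has exactly one arrow $s\xrightarrow{x|y}t$ for each $s\in S$ and $x\in X$. Its dual $\dual(\cA)$ has the arrows $x\xrightarrow{s|t}y$. The automaton is bireversible if the following maps are bijections (see \cite{Fr2}):
\[
x\mapsto y\ \text{ for each fixed } s,\qquad s\mapsto t\ \text{ for each fixed } x,\qquad (s,x)\mapsto(t,y).
\]
Each state then defines a permutation of $X^*$, and these permutations generate the group $G_\cA$. In a word $w$ over $S$ the leftmost state acts first. When $w$ reads a letter $x$, it outputs a letter and turns into a word $w|_x$ of the same length, called the section of $w$ at $x$. The maps $w\mapsto w|_x$ are permutations of $S^m$ compatible with taking prefixes, and they generate $G_{\dual(\cA)}$. Sections of a word that is trivial in $G_\cA$ are trivial. Since $S^m$ is finite, the set of trivial words is invariant under $G_{\dual(\cA)}$.

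Let $P$ be the graph product of finite groups $V_i$, $i\in I$. We call the vertices of $I$ \emph{types}. Two distinct types that are not adjacent are \emph{opposed}. We write elements of $P$ as words in the non-trivial elements of the groups $V_i$. A word is \emph{reduced} if between any two letters of the same type $i$ there is a letter of a type opposed to $i$. By the normal form theorem of Green \cite{Gre}, every word can be made reduced by swapping neighbouring letters of adjacent types and multiplying neighbouring letters of the same type. Moreover, reduced words representing the same element differ by swaps only.

The chambers of the building $\Delta(P)$ are the elements of $P$, and its $i$-panels are the cosets $cV_i$. An automorphism is a permutation of the chambers that maps $i$-panels onto $i$-panels for every $i$. The geometric realization of $\Delta(P)$ is a locally finite CAT(0) cube complex \cite{Dav}. The group $P$ is hyperbolic if the graph has no induced $4$-cycle \cite{Mei}.

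A \emph{gallery} is a sequence of chambers $c_0,\ldots,c_m$ with $c_l=c_{l-1}x_l$, where each $x_l$ is a non-trivial element of some $V_i$. Let $P_i$ be the subgroup generated by $V_i$ and the groups $V_k$ with $k$ adjacent to $i$. The \emph{$i$-wall} through a chamber $c$ is the coset $cP_i$, labelled by $i$. A step from $c$ to $cx$ with $x\in V_i$ \emph{crosses} this wall. Swapping and multiplying letters creates no new crossed wall. A reduced word crosses no wall twice: the part between two crossings would lie in $P_i$, so it would have no letter opposed to $i$. We obtain the following fact.
\begin{itemize}
\item[(W)] Every gallery can be replaced by one with the same ends which is not longer, crosses no new wall, and crosses no wall twice.
\end{itemize}

Suppose now that every $V_i$ is the vector space $\Z_2^n$ with $n\geq3$, so that $\GL(V_i)$ is a non-abelian simple group. Let $U(P)$ be the group of automorphisms $g$ of $\Delta(P)$ such that for each chamber $c$ and each type $i$ there is $L\in\GL(V_i)$ with
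\[
g(cx)=g(c)\,L(x)\qquad\text{for all }x\in V_i .
\]
The map $L$ does not change when $c$ moves inside its $i$-panel. If $k$ is adjacent to $i$, then comparing $g(cxx')$ with $g(cx'x)$ for $x'\in V_k$ shows that $L$ does not change when $c$ moves inside its $k$-panel either. So $L$ depends only on $g$ and on the $i$-wall $\omega$ through $c$. We denote it by $L(g,\omega)$ and call it the \emph{linear part} of $g$ on $\omega$. We have
\[
L(gh,\omega)=L(g,h\omega)L(h,\omega).
\]
In particular $L(\cdot,\omega)$ is a homomorphism on the stabilizer of $\omega$. If $g$ fixes the first chamber of a gallery and has trivial linear parts on the walls crossed, then it fixes every chamber of the gallery.

With the topology of pointwise convergence, $U(P)$ is locally compact. It is generated by $P$ and the compact stabilizer of a chamber. It is the universal group of De Medts, Silva and Struyve for the colouring of chambers by the retractions $P\to V_i$, with the affine groups of the spaces $V_i$ as local groups. We will use two published results.
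\begin{itemize}
\item[(U)] \cite{DSS} The universal group of a thick right-angled building of irreducible type and rank at least $2$ is simple, provided that each local group is transitive and generated by its point stabilizers. Hence $U(P)$ is simple if $I$ is irreducible.
\item[(N)] \cite[Theorem~1.1]{BS} Let $G_1,G_2$ be non-discrete, compactly generated, locally compact groups, not both isomorphic to $\mathbb{R}$, in which every non-trivial closed normal subgroup is cocompact. Let $\Gamma<G_1\times G_2$ be a cocompact lattice with dense projections to both factors. Then every non-trivial normal subgroup of $\Gamma$ has finite index.
\end{itemize}

\section{Proof of Theorem~\ref{thm_graph}}

Let $P$ be the graph product of finite groups $V_i$, $i\in I$, with $|V_i|\geq3$. We write these groups multiplicatively and let $V_0$ be the trivial group. The states of the automaton $\cA$ are the non-trivial elements of the groups $V_i$. Its letters are the tuples $(i,k,\sigma,u,v)$, where $i\in I$, $k$ is either $0$ or a type opposed to $i$, $\sigma\in\Sym(V_i)$, $u\in V_i$ and $v\in V_k$. Put $\sigma_v=\sigma$ if $v=1$, and let $\sigma_v$ be the identity otherwise. A state $s$ reads the letter $(i,k,\sigma,u,v)$ as follows:
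\begin{center}
\begin{tabular}{|c|c|c|}
\hline
type of $s$ & output & next state\\ \hline
$i$ & $(i,k,\sigma,us,v)$ & $\sigma_v(u)^{-1}\sigma_v(us)$\\
$k$ & $(i,k,\sigma,u,vs)$ & $s$\\
other & $(i,k,\sigma,u,v)$ & $s$\\ \hline
\end{tabular}
\end{center}
Thus a letter keeps track of the product of the states of type $k$, and it changes states of type $i$ only when this product has one particular value.

\begin{lemma}\label{lem_bir}
The automaton $\cA$ is bireversible, and $G_\cA$ is a quotient of $P$.
\end{lemma}
\begin{proof}
Each state acts on letters by right multiplication in one coordinate, so bijectively. For a fixed letter, the map $s\mapsto\sigma_v(u)^{-1}\sigma_v(us)$ permutes $V_i\setminus\{1\}$. In the first row of the table, the output determines $us$, and the next state then determines $\sigma_v(u)$, hence $u$ and $s$. The other rows are clearly invertible too. So $\cA$ is bireversible.

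Extend the table to $s=1$, which then changes no letter and stays equal to $1$. If $s,s'$ have the same type, the word $ss'$ gives the same output as the product of $s$ and $s'$. The two sections are equal in $P$, because the product of the next states telescopes. If $s,s'$ have adjacent types, at most one of these types lies in $\{i,k\}$. So $ss'$ and $s's$ give the same output and their sections differ by a swap. Hence words equal in $P$ have equal outputs and sections equal in $P$. By induction on the length of the input they act in the same way.
\end{proof}

\begin{lemma}\label{lem_trans}
The group $G_{\dual(\cA)}$ acts transitively on the reduced words with a given sequence of types $i_1,\ldots,i_m$.
\end{lemma}
\begin{proof}
The action preserves types. By induction on $m$, it is enough to find one word $w$ with types $i_1,\ldots,i_{m-1}$ whose stabilizer is transitive on the possible last letters. Put $i=i_m$.

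If $i$ does not occur among $i_1,\ldots,i_{m-1}$, take any $w$ and put $k=0$, $v_0=1$. Otherwise some type $k$ opposed to $i$ occurs in this sequence after the last occurrence of $i$. Let $h$ be the total number of occurrences of $k$ in the sequence. Since $|V_k|\geq3$, there are non-trivial $v_0,\ldots,v_{h-1}\in V_k$ with consecutive terms distinct. Put $v_h=1$. Take for the letters of type $k$ in $w$ the elements $v_{l-1}^{-1}v_l$, $l=1,\ldots,h$, and choose the other letters arbitrarily.

Let $u$ be the inverse of the product of the letters of type $i$ in $w$, and let $\sigma\in\Sym(V_i)$ fix $1$. When $w$ reads $x=(i,k,\sigma,u,v_0)$, all its letters of type $i$ are met while the last coordinate is non-trivial. So $w|_x=w$, and the output is $(i,k,\sigma,1,1)$. Therefore $(ws)|_x=w\sigma(s)$ for every non-trivial $s\in V_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_graph}]
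Suppose that a non-empty reduced word $ws$, with $s\in V_i$, is trivial in $G_\cA$. Choose $s'\in V_i\setminus\{1,s\}$. By Lemma~\ref{lem_trans} the word $ws'$ is also trivial. Then so is the state $s^{-1}s'$. But this state moves every letter with first coordinate $i$. Hence the epimorphism $P\to G_\cA$ is injective.
\end{proof}

\section{Proof of Theorem~\ref{thm_main}}

We regard $I$ and $J$ as disjoint and call them the two \emph{sides}. The words adjacent and opposed apply only to types on the same side. For each type $l\in I\cup J$ let $V_l=\Z_2^n$, with a cyclically ordered basis $E_l$. Denote by $e^+$ the successor of a basis vector $e$, and let $E$ be the union of the bases. The group $\Gamma$ will be defined by two maps $r:E\to I\cup J$ and $f:E\to E$.

\begin{lemma}\label{lem_data}
For all sufficiently large even $n$ there are maps $r$ and $f$ with the following properties.
\begin{itemize}
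\item[\rm(C1)] The map $r$ sends $E_l$ onto the side not containing $l$. The types $r(e)$ and $r(e^+)$ are opposed for every $e$.
\item[\rm(C2)] If $e\in E_l$, then $f(e)\in E_{r(e)}$, $r(f(e))=l$ and $f(f(e))\neq e$.
\item[\rm(C3)] Each $E_l$ contains a vector $e$ with $f^{-1}(f(e))=\{e\}$ and $f^{-1}(f(e^+))=\{e^+\}$.
\item[\rm(C4)] For every ordered pair $(k,l)$ of opposed types there is $s\in E$ with $r(s)=k$, $r(s^+)=l$, $s\notin f(E)$ and $s^+\in f(E)$.
\item[\rm(C5)] There are opposed types $i,i'\in I$, opposed types $j,j'\in J$, and vectors $a,b\in E_i$, $a',b'\in E_{i'}$, $s\in E_j$, $s'\in E_{j'}$ such that
\[
f(a)=f(b)=s^+,\quad f(a')=f(b')=s'^+,\quad f(s)=a'^+,\quad f(s')=a^+ .
\]
These six vectors and their successors are twelve distinct vectors, and $f$ maps the six successors outside this set of twelve.
\end{itemize}
If $I$ and $J$ are copies of the same graph, then $r$ and $f$ can be chosen to commute with the exchange of the two sides.
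\end{lemma}
\begin{proof}
Condition (C1) says that $r$ is given on $E_l$ by a closed walk of length $n$ which visits every vertex of the complement of the graph on the other side. Call $(r(e),r(e^+))$ the \emph{kind} of the pair $\{e,e^+\}$. The complement is connected and has an edge, so we may go back and forth many times along each of its edges. Thus, for any given $M$ and all large even $n$, we can arrange that each $E_l$ contains $M$ pairs of every possible kind, all of them disjoint.

Below we reserve pairs of prescribed kinds and single vectors with prescribed values of $r$. Their number depends only on $I$ and $J$, so for large $M$ they can all be chosen disjoint.

First, for each $i\in I$ and $j\in J$, reserve $p_0,p_1,p_2\in E_i$ with $r=j$ and $q_0,q_1,q_2\in E_j$ with $r=i$. Put $f(p_t)=q_{t+1}$ and $f(q_t)=p_{t+1}$, with indices modulo $3$. Call these vectors \emph{special}.

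For (C3), reserve a pair $\{e,e^+\}$ in $E_l$, together with a vector of $E_{r(e)}$ and a vector of $E_{r(e^+)}$, both with $r=l$. Declare the last two to be $f(e)$ and $f(e^+)$.

For (C4), reserve a pair $\{s,s^+\}$ of kind $(k,l)$ in some basis $E_h$ on the other side. Reserve also $e\in E_l$ with $r(e)=h$, and put $f(e)=s^+$.

For (C5), reserve pairs starting with $a,b$ of kind $(j,j')$, with $a',b'$ of kind $(j',j)$, with $s$ of kind $(i',i)$, and with $s'$ of kind $(i,i')$. Define $f$ on these six vectors as required.

Finally, if $f(e)$ is still undefined, let it be the special vector with index $0$ which has type $r(e)$ and whose value of $r$ is the type of $e$.

Then $f(f(e))$ is special for every $e$, and it differs from $e$ when $e$ is special. So (C2) holds, and the other conditions hold by construction. In the symmetric case use the same walks and the same special vectors on both sides. Make every other reservation together with its mirror image, keeping the two disjoint.
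\end{proof}

Let $\Gamma$ be the quotient of the free product $P*Q$ by the relations
\begin{equation}\label{eqn_pres}
[e,f(e)]=e^+\quad\text{for all }e\in E,
\end{equation}
together with the relations saying that all other pairs of basis vectors from different sides commute. It is finitely presented. For basis vectors $x,y$ from different sides put
\[
x*y=\begin{cases}x^+&\text{if }f(x)=y,\\ 0&\text{otherwise.}\end{cases}
\]
Extend this operation bilinearly and write $x^y=x+x*y$.

\begin{lemma}\label{lem_product}
The groups $P$ and $Q$ embed in $\Gamma$, and $\Gamma=PQ$, $P\cap Q=1$. For $x\in V_i$, $y\in V_j$ with $i\in I$, $j\in J$ we have
\begin{equation}\label{eqn_square}
y\,x=x^y\,y^x\qquad\text{and}\qquad x\,y=y^x\,x^y .
\end{equation}
\end{lemma}
\begin{proof}
Let $I_0\subset I$ and $J_0\subset J$ be cliques, and let $V$ be the direct sum of the spaces $V_l$ with $l\in I_0\cup J_0$. Let $Z\subset V$ be spanned by the vectors $e^+$ with $e,f(e)\in V$. Every product $x*y$ of vectors in $V$ lies in $Z$.

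By (C2), a basis vector $z$ has a non-zero product, in either order, only with vectors of type $r(z)$. If $e,f(e)\in V$, then $r(e)$ lies in one of the two cliques. By (C1), $r(e^+)$ does not. So every product of a vector in $Z$ with a vector in $V$ is zero. It follows that the formula
\[
(x,y)(x',y')=(x+x'+x'*y,\ y+y'+y*x')
\]
defines a group structure on $V$ in which $Z$ is central. Here the two coordinates belong to the two sides. This finite group $\Gamma(I_0,J_0)$ is presented by the relations of $\Gamma$ among the basis vectors of $V$. It satisfies \eqref{eqn_square}, and each of its elements is uniquely a product $xy$. In particular \eqref{eqn_square} holds in $\Gamma$, and so $\Gamma=PQ$.

Take a word $q$ in the vertex groups of $Q$ and a word $p$ in those of $P$. Pass every letter of $q$ through every letter of $p$ by the first rule in \eqref{eqn_square}. This fills a rectangle with squares and turns $qp$ into a word $q(p)\,q|_p$.

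Each defining relation of $P$ involves only types from one clique $I_0$. When a letter $y\in V_j$ passes through the two sides of such a relation, the computation takes place in $\Gamma(I_0,\{j\})$. So it yields the same letter of $V_j$ and two words equal in $P$. Consequently, applying a relation to $p$ changes neither the word $q|_p$ nor the element $q(p)\in P$. The symmetric statement holds for $q$. Hence $q(p)\in P$ and $q|_p\in Q$ are well defined for $p\in P$ and $q\in Q$.

Now define a multiplication on the set $P\times Q$ by
\[
(p,q)(p',q')=(p\cdot q(p'),\ q|_{p'}\cdot q').
\]
It is associative, since both ways of computing a triple product fill the same rectangles. It makes $P\times Q$ a group with subgroups $P$ and $Q$, and the relations of $\Gamma$ hold in it. As $\Gamma=PQ$, this group is $\Gamma$.
\end{proof}

Identify a chamber $c\in P$ with the coset $cQ\in\Gamma/Q$, so that $\Gamma$ acts on the chambers of $\Delta(P)$. If $\gamma c=c'q$ with $c'\in P$ and $q\in Q$, then $\gamma(cx)=c'q(x)$ for $x\in V_i$. The map $x\mapsto q(x)$ is a composition of the linear maps $x\mapsto x^y$. Thus $\Gamma$ acts through $U(P)$. In the same way it acts on $\Delta(Q)=\Gamma/P$ through $U(Q)$.

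The stabilizers of the two base chambers are $Q$ and $P$. So by Lemma~\ref{lem_product} the action on pairs of chambers is simply transitive, and $\Gamma$ is a cocompact lattice in $U(P)\times U(Q)$. Our next aim is to show that its projections are dense. We use only the symmetric conditions (C1)--(C4), so it suffices to consider $\Delta(P)$.

\begin{lemma}\label{lem_local}
\begin{enumerate}
\item The stabilizer $\Gamma_c$ of a chamber $c$ realizes arbitrary linear parts simultaneously on all walls through $c$.
\item Let $c,c'$ be distinct chambers of a $k$-panel, and let $i$ be opposed to $k$. Some element of $\Gamma_{c'}$ has trivial linear parts on all walls through $c'$ and a non-trivial linear part on the $i$-wall through $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. We may take $c=1$, so that $\Gamma_c=Q$. A basis vector $y$ on the side $J$ acts trivially on $V_i$ unless $r(y)=i$. So it is enough to show that the image $H$ of $Q$ in each $\GL(V_i)$ is the whole group.

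By (C3), we can number $E_i$ cyclically as $e_1,\ldots,e_n$ so that $f(e_n)$ moves only $e_n$ and $f(e_1)$ moves only $e_1$. Let $e_l^*$ be the dual basis, and let $T(v,\varphi)$ denote the map $x\mapsto x+\varphi(x)v$. Then $H$ contains $T(e_2,e_1^*)$ and $T(e_1,e_n^*)$. For $2\leq l\leq n-1$, the involution $L_l\in H$ induced by $f(e_l)$ satisfies
\[
L_le_1=e_1,\qquad e_1^*L_l=e_1^*,\qquad L_le_l=e_l+e_{l+1},\qquad e_{l+1}^*L_l=e_{l+1}^*+e_l^* .
\]
Conjugating by $L_2,\ldots,L_{n-1}$ in turn, we find that $T(e_l,e_1^*)\in H$ for all $l\geq2$. Conjugating in the reverse order, we find that $T(e_1,e_l^*)\in H$ for all $l\geq2$. These elementary matrices generate $\GL(V_i)$.

2. Take $s$ from (C4) for the pair $(k,i)$, and put $x=f(s)\in V_k$. Since $s\notin f(E)$, the element $s$ has trivial linear parts on all walls through $1$. We have $sx=x\,ss^+$. So the linear part of $s$ on the $i$-wall through $x$ is the action of $s^+$ on $V_i$. This action is non-trivial, because $s^+\in f(E)$ and $r(s^+)=i$. This proves the claim for $(c',c)=(1,x)$. By part~1, $\Gamma$ is transitive on ordered pairs of distinct chambers lying in a common $k$-panel.
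\end{proof}

A finite set $\Sigma$ of walls is \emph{accessible} from a chamber $c$ if each of its walls can be reached from $c$ by a gallery crossing only walls of $\Sigma$. The elements of $\Gamma_c$ with trivial linear parts on all walls of $\Sigma$ then fix these galleries. So they stabilize each wall of $\Sigma$ and form a subgroup $\Gamma(c,\Sigma)$.

Let $\omega$ be an $i$-wall through $c$. We say that $\omega$ is \emph{free over} $(c,\Sigma)$ if $L(\cdot,\omega)$ maps $\Gamma(c,\Sigma)$ onto $\GL(V_i)$. We say that a wall $\tau$ \emph{controls $\omega$ at $c$} if every $g\in\Gamma_c$ with $g\tau=\tau$ and $L(g,\tau)=1$ satisfies $L(g,\omega)=1$. The next lemma shows that a failure of freeness is always caused by a single wall.

\begin{lemma}\label{lem_pair}
Let $\Sigma$ be accessible from $c$, and let $\omega\notin\Sigma$ be a wall through $c$. If no wall of $\Sigma$ controls $\omega$ at $c$, then $\omega$ is free over $(c,\Sigma)$.
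\end{lemma}
\begin{proof}
List $\Sigma$ as $\tau_1,\ldots,\tau_m$, in order of the length of a shortest gallery from $c$ that reaches the wall and crosses only walls of $\Sigma$. Then $\tau_l$ is reached by crossing only walls $\tau_h$ with $h<l$. Let $\Sigma_l$ be the union of the $\Gamma_c$-orbits of $\tau_1,\ldots,\tau_l$. This set is finite, accessible and $\Gamma_c$-invariant. So $K_l=\Gamma(c,\Sigma_l)$ is normal in $K_0=\Gamma_c$.

The homomorphism $\theta=L(\cdot,\omega)$ maps $\Gamma_c$ onto the simple group $G=\GL(V_i)$, by Lemma~\ref{lem_local}. Suppose that $\omega$ is not free over $(c,\Sigma)$. Then $\theta(K_m)=1$, so there is $l$ with $\theta(K_{l-1})=G$ and $\theta(K_l)=1$.

The group $K=K_{l-1}$ stabilizes each wall $\tau$ in the orbit of $\tau_l$. Let $K^\tau$ be the kernel of $L(\cdot,\tau)$ on $K$. These finitely many normal subgroups of $K$ are conjugate under $\Gamma_c$, so their images under $\theta$ are either all trivial or all equal to $G$. Their intersection is $K_l$, and it contains their iterated commutator. Since $G$ is perfect and $\theta(K_l)=1$, the images are all trivial.

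Let $g\in\Gamma_c$ stabilize $\tau_l$, with $L(g,\tau_l)=1$. Then $[g,K]\subset K^{\tau_l}$. So $\theta(g)$ commutes with $\theta(K)=G$ and is therefore trivial. Thus $\tau_l$ controls $\omega$ at $c$, a contradiction.
\end{proof}

\begin{lemma}\label{lem_control}
Let $\omega$ be a wall through $c$, and let $\tau\neq\omega$ be a wall that can be reached from $c$ without crossing $\omega$. Then $\tau$ does not control $\omega$ at $c$.
\end{lemma}
\begin{proof}
Let $c=c_0,\ldots,c_m$ be a shortest gallery from $c$ to $\tau$ not crossing $\omega$. We use induction on $m$, for all triples $(c,\omega,\tau)$ at once. Let $i$ and $i'$ be the types of $\omega$ and $\tau$. For $m=0$ the claim follows from part~1 of Lemma~\ref{lem_local}.

Let $m\geq1$. By (W) and minimality, we may assume that the crossed walls $\omega_1,\ldots,\omega_m$ are distinct and differ from $\tau$. Since $c_{m-1}\notin\tau$, the type $k$ of the last step is opposed to $i'$.

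Suppose that $m=1$. Then $k\neq i$. If $k$ is opposed to $i$, apply part~2 of Lemma~\ref{lem_local} with $c'=c_1$. If $k$ is adjacent to $i$, then $\omega$ passes through $c_1$. Part~1 then gives an element of $\Gamma_{c_1}$ whose linear part is non-trivial on $\omega$ and trivial on the other walls through $c_1$. In both cases the element fixes $c$ and shows that $\tau$ does not control $\omega$.

Now let $m\geq2$, and suppose that $\tau$ controls $\omega$ at $c$. By Lemma~\ref{lem_pair} and the induction hypothesis, a wall through a chamber $d$ is free over $(d,\Sigma)$ whenever it is not in $\Sigma$ and $\Sigma$ is accessible from $d$ by galleries of length less than $m$. We apply this three times.

First, $\omega_m$ is free over $(c_{m-1},\{\omega_1,\ldots,\omega_{m-1}\})$. So some $h\in\Gamma$ fixes $c_0,\ldots,c_{m-1}$ and moves $c_m$ to another chamber of the same $k$-panel. Put $\tau'=h\tau$. Since $k$ is opposed to $i'$, we have $V_k\cap P_{i'}=1$, and hence $\tau'\neq\tau$. Since $h$ fixes $c$, the wall $\tau'$ also controls $\omega$ at $c$.

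Second, $\tau$ is free over $(c_m,\{\omega_1,\ldots,\omega_m,\tau'\})$. Indeed, $\omega_l$ is reached by going back $m-l$ steps, and $\tau'$ is reached by one step across $\omega_m$. Let $g$ be an element of the corresponding subgroup with $L(g,\tau)\neq1$. It fixes $c$, stabilizes $\tau'$ and has trivial linear part on $\tau'$. Therefore $L(g,\omega)=1$.

Third, $\omega$ is free over $(c,\{\omega_1,\ldots,\omega_m\})$. Put $H=\Gamma(c,\{\omega_1,\ldots,\omega_m\})$. This group contains the subgroup used in the second step. So both $L(\cdot,\omega)$ and $L(\cdot,\tau)$ are surjective on $H$. As $\tau$ controls $\omega$, the first factors through the second by an epimorphism $\GL(V_{i'})\to\GL(V_i)$. This epimorphism is injective, because $\GL(V_{i'})$ is simple. But $g\in H$ has $L(g,\tau)\neq1$ and $L(g,\omega)=1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem_dense}
The group $U(P)$ is not discrete, and the image of $\Gamma$ is dense in it.
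\end{lemma}
\begin{proof}
List all walls as $\omega_1,\omega_2,\ldots$ in order of their distance from the chamber $1$, and put $\Sigma_m=\{\omega_1,\ldots,\omega_m\}$. A shortest gallery from $1$ to $\omega_{m+1}$ crosses only walls of $\Sigma_m$. If $c$ is its last chamber, then $\Sigma_m$ is accessible from both $1$ and $c$, and $\Gamma(1,\Sigma_m)=\Gamma(c,\Sigma_m)$. By Lemmas~\ref{lem_pair} and~\ref{lem_control}, this group realizes every linear part on $\omega_{m+1}$. For large $m$ it fixes any given ball, so $U(P)$ is not discrete.

Let $u\in U(P)$. Multiplying by an element of $P$, we may assume that $u$ fixes $1$. Multiplying successively by elements of the groups $\Gamma(1,\Sigma_m)$, $m=0,1,2,\ldots$, we make the linear parts trivial on as many walls of the list as we like. The resulting elements of $\Gamma u$ tend to the identity.
\end{proof}

It remains to exclude finite quotients. Condition (C5) provides a subgroup which acts by affine maps of formal power series, as the lamplighter automata do. The following argument is a concrete form of the mechanism behind the examples in \cite{BM2,Wise}.

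\begin{lemma}\label{lem_finite}
The group $\Gamma$ has no non-trivial finite quotient.
\end{lemma}
\begin{proof}
Among the twelve vectors of (C5), the only non-zero products are
\begin{align*}
a*s^+&=a^+, & a'*s'^+&=a'^+, & s*a'^+&=s^+,\\
b*s^+&=b^+, & b'*s'^+&=b'^+, & s'*a^+&=s'^+ .
\end{align*}
Put $P_0=\langle a,a^+,a',a'^+\rangle$ and $Q_0=\langle s,s^+,s',s'^+\rangle$. Then $q(p)\in P_0$ and $q|_p\in Q_0$ for all $p\in P_0$, $q\in Q_0$. Let $\varepsilon(q),\varepsilon'(q)\in\Z_2$ be the exponent sums of $s^+$ and $s'^+$ in $q\in Q_0$. The element $q$ acts trivially on the span of $a,a^+$ if $\varepsilon(q)=0$, and on the span of $a',a'^+$ if $\varepsilon'(q)=0$. Moreover,
\begin{equation}\label{eqn_detect}
[q,b]=(b^+)^{\varepsilon(q)},\qquad [q,b']=(b'^+)^{\varepsilon'(q)} .
\end{equation}

Consider the chambers $u_1v_1\cdots u_mv_m\in P_0$, where $u_l=a+\alpha_la^+$ and $v_l=a'+\beta_la'^+$ with $\alpha_l,\beta_l\in\Z_2$. These words are reduced, and distinct words give distinct chambers. By \eqref{eqn_square}, the element $s$ adds $\beta_1+\cdots+\beta_{l-1}$ to each $\alpha_l$, and $s'$ adds $\alpha_1+\cdots+\alpha_l$ to each $\beta_l$. So on the pair of series $\sum\alpha_lz^l$, $\sum\beta_lz^l$, truncated at degree $m$, they act by the matrices
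\[
\begin{pmatrix}1&z/(1+z)\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\1/(1+z)&1\end{pmatrix}.
\]
The product of these matrices has trace $z/(1+z)^2$, which is transcendental over $\Z_2$. So the product has infinite order. Hence every positive power of $ss'$ moves some chamber of $P_0$.

Let $N$ be a normal subgroup of finite index in $\Gamma$, and let $g\in N$ be a positive power of $ss'$. Since $g$ fixes $1$, there is a chamber $c\in P_0$ fixed by $g$ such that $g$ moves $cx$ for some $x$ in the span of $a,a^+$ or of $a',a'^+$. Then $q=c^{-1}gc=g|_c$ lies in $N\cap Q_0$ and moves $x$. So $\varepsilon(q)=1$ or $\varepsilon'(q)=1$. By \eqref{eqn_detect}, $N$ contains $b^+$ or $b'^+$.

By \eqref{eqn_pres}, if $N$ contains $e$ or $f(e)$, then it contains $e^+$. So $N$ contains a whole basis $E_l$ as soon as it contains one of its vectors. By (C1), every basis on the other side has a vector $e$ with $f(e)\in E_l$. Hence $N$ contains all bases on that side, and then all of $E$.
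\end{proof}

We can now complete the proof.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The group $\Gamma$ is a cocompact lattice in $U(P)\times U(Q)$ and acts simply transitively on the chambers of $\Delta(P)\times\Delta(Q)$. Both factors are totally disconnected and compactly generated, and they are simple by (U). By Lemma~\ref{lem_dense} they are non-discrete and the projections are dense. So (N) shows that every non-trivial normal subgroup of $\Gamma$ has finite index. By Lemma~\ref{lem_finite}, $\Gamma$ is simple.

Let $\cA$ be the automaton whose states are the non-zero vectors $x$ of the spaces $V_i$, $i\in I$, whose letters are the non-zero vectors $y$ of the spaces $V_j$, $j\in J$, and whose arrows are
\[
x\xrightarrow{\ y\,|\,y^x\ }x^y .
\]
In the proof of Lemma~\ref{lem_product} we saw that $x*y$ and $y*x$ have zero product with all vectors of $V_i\oplus V_j$. So the maps $y\mapsto y^x$, $x\mapsto x^y$ and $(x,y)\mapsto(x^y,y^x)$ are involutions, and $\cA$ is bireversible.

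A word $p$ in the states transforms $y_1\ldots y_m$ into $y'_1\ldots y'_m$ exactly when passing $y_m\cdots y_1$ through $p$ yields $y'_m\cdots y'_1$. By the same proof, the result depends only on the element $p\in P$. So $G_\cA$ is a quotient of $P$. If $p$ acts trivially on words, then it fixes every coset in $P\backslash\Gamma$. The simple group $\Gamma$ acts faithfully on these cosets, so $p=1$. Hence $G_\cA\cong P$.

The dual automaton is given by the same formula with the sides exchanged. So it generates $Q$. For the symmetric choice in Lemma~\ref{lem_data}, the exchange of sides carries $\cA$ to $\dual(\cA)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
The group $\Gamma$ acts properly and cocompactly on the product of the geometric realizations of the two buildings. A cycle of length $p\geq5$ is irreducible, and the corresponding building is $I_{p,2^n}$ \cite{Bou}. This gives the first statement.

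Adding an isolated vertex makes any non-empty graph irreducible and creates no induced $4$-cycle. By the normal form theorem, $P$ contains the right-angled Coxeter group of every induced subgraph of $I$. There are graphs without induced $4$-cycles whose Coxeter groups have arbitrarily large virtual cohomological dimension \cite{JS}. Taking such a graph with an isolated vertex added as both $I$ and $J$ gives the second statement. Every right-angled Artin group embeds in a right-angled Coxeter group \cite{DJ}, which gives the third.
\end{proof}

\begin{remark}
By the third statement, every fundamental group of a compact special cube complex \cite{HW} embeds in a simple group acting properly and cocompactly on a CAT(0) cube complex. The same holds for $\Z^d$ with $d$ arbitrary, so the dimensions of these simple groups are unbounded, whichever complexes they act on.
\end{remark}

\begin{remark}
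The simple groups constructed here contain torsion, and the thickness of the buildings is a large power of $2$. We do not obtain torsion-free lattices, or lattices in products of three factors. Our results also leave open whether a bireversible automaton can generate an infinite torsion group or a group of intermediate growth.
\end{remark}

\end{document}
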